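\documentclass[12pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[letterpaper,textwidth=6in,textheight=8.7in,centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Spec}{\mathcal{S}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}

\title[Ellipticity of three closed characteristics]
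{Ellipticity on star-shaped hypersurfaces in \(\R^6\) with three closed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(\Sigma\subset\R^6\) be a smooth compact star-shaped hypersurface whose
closed characteristics are nondegenerate, together with all their iterates. We
prove that if \(\Sigma\) has at most three prime closed characteristics, then it
has exactly three and all of them are elliptic. Their periods, and the indices of
all their iterates, are those of an irrational ellipsoid. No convexity, symmetry,
index or mean index condition is assumed. Smith theory and a common index jump
reduce the problem to two exceptional configurations. One is excluded by
concatenating cycles, and the other by examining an iterate of large prime order.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let \(\Sigma\) be the smooth boundary of a bounded domain in \(\R^{2n}=\C^n\),
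\(n\ge2\), that contains the origin. We call \(\Sigma\) \emph{star-shaped} if it
is transverse to the radial vector field. In that case let \(H\) be the function
which is positively homogeneous of degree two and equals one on \(\Sigma\). The
\emph{closed characteristics} of \(\Sigma\) are the periodic solutions of
\[
 \dot y=J\nabla H(y),\qquad y(t)\in\Sigma,
\]
where \(J\) is multiplication by \(i\). They are the closed Reeb orbits of the
standard contact form on \(\Sigma\). Let \(\PP\) be the set of prime closed
characteristics, taken up to time translation. For \(y\in\PP\) we write \(T_y\)
for the least period, \(y^m\) for the \(m\)-fold iterate, \(\mu_y(m)\) for the
transverse Conley--Zehnder index of \(y^m\), and
\(\Delta_y=\lim_{m\to\infty}\mu_y(m)/m\) for the mean index.

The iterate \(y^m\) is \emph{nondegenerate} if one is not an eigenvalue of its
linearized transverse return map. A closed characteristic is \emph{elliptic} if
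all eigenvalues of this map lie on the unit circle. It is \emph{irrationally
elliptic} if, in addition, the map is semisimple and no eigenvalue is a root of
unity. A nondegenerate flow is \emph{dynamically convex} if
\(\mu_y(m)\ge n+1\) for all \(y\) and \(m\).

An irrational ellipsoid has \(n\) prime closed characteristics, which is
conjecturally the least possible number, and all of them are elliptic. The
stability problem for minimal flows asks whether ellipticity follows from this
orbit count alone. For \(n=2\) the answer is yes, by a theorem of
Cristofaro-Gardiner, Hryniewicz, Hutchings, and Liu~\cite{CGHHL}. We settle the
nondegenerate case for \(n=3\).

\begin{theorem}\label{thm:main}
Let \(\Sigma\subset\R^6\) be a smooth compact star-shaped hypersurface. Assume
that
\begin{itemize}
 \item[\textup{(H1)}] all iterates of all prime closed characteristics are
 nondegenerate;
 \item[\textup{(H2)}] there are at most three prime closed characteristics.
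\end{itemize}
Then there are exactly three prime closed characteristics. All three are
elliptic, and at least two are irrationally elliptic.
\end{theorem}

The main work is to determine every index of such a flow.

\begin{theorem}\label{thm:indices}
Under the hypotheses of Theorem~\ref{thm:main}, one has
\(\PP=\{y_1,y_2,y_3\}\). The least periods \(T_1,T_2,T_3\) have pairwise
irrational ratios, and
\begin{equation}\label{eq:ellipsoid}
 \mu_{y_i}(m)=2+2\sum_{j=1}^3\left\lfloor\frac{mT_i}{T_j}\right\rfloor
 \qquad(1\le i\le3,\ m\ge1).
\end{equation}
In particular, the flow is dynamically convex.
\end{theorem}

\begin{corollary}\label{cor:four}
Let \(\Sigma\subset\R^6\) be a smooth compact star-shaped hypersurface satisfying
\textup{(H1)}. If some closed characteristic is not elliptic, or has
Conley--Zehnder index at most three, then \(\Sigma\) has at least four prime
closed characteristics.
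\end{corollary}

Formula~\eqref{eq:ellipsoid} is the index formula of the ellipsoid with the same
periods, and every triple of periods with pairwise irrational ratios occurs; see
Example~\ref{ex:ellipsoid}. \c{C}ineli, Ginzburg, and
G\"urel~\cite[\S1.2.2]{CGG2} conjecture that a nondegenerate flow with finitely
many prime closed characteristics is dynamically convex.
Theorem~\ref{thm:indices} proves this in \(\R^6\) at the minimal orbit count. We
do not decide whether a larger finite count can occur.

Most earlier stability results concern convex hypersurfaces.
Ekeland~\cite{Ek86} found an elliptic closed characteristic under a pinching
condition. When a convex hypersurface in \(\R^4\) has exactly two prime closed
characteristics, Long~\cite{Long} proved that both are elliptic. Wang, Hu, and
Long~\cite{WHL} improved this to irrational ellipticity, and conjectured the same
conclusion in every dimension whenever \(\PP\) is finite. For convex
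hypersurfaces with \(\PP\) finite, Long and Zhu~\cite{LZ} obtained one elliptic
closed characteristic and Hu and Ou~\cite{HO} obtained two. For convex
hypersurfaces in \(\R^6\), Wang~\cite{Wang} obtained two elliptic closed
characteristics when \(\#\PP=3\), and Liu and Ou~\cite{LO} obtained three when
\(\PP\) is finite and the flow is nondegenerate.

For star-shaped hypersurfaces with \(n\ge3\), the known results replace convexity
by a condition on the indices. Li, Liu, and Wang~\cite{LiLiuWang} found two
irrationally elliptic closed characteristics for dynamically convex flows with
\(\#\PP=n\). Duan and Qi proved ellipticity for three nondegenerate closed
characteristics in \(\R^6\) under an index condition weaker than dynamical
convexity; see the account in~\cite[\S1.2.2]{CGG3}. We shall use the following
result, which turns Theorem~\ref{thm:indices} into Theorem~\ref{thm:main}.

\begin{theorem}[{\c{C}ineli--Ginzburg--G\"urel \cite[Corollary~B and Theorem~D]{CGG3}}]
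\label{thm:CGG}
Suppose that the flow on a smooth compact star-shaped hypersurface in \(\R^6\) is
nondegenerate and dynamically convex, and that \(\PP\) is finite. Then
\(\#\PP=3\), every element of \(\PP\) is elliptic, and at least two are
irrationally elliptic.
\end{theorem}

The closest predecessor of Theorem~\ref{thm:indices} is due to Fan and
Zhao~\cite[Corollary~4.4]{FZ}. They deduce dynamical convexity from
\textup{(H1)} and \(\#\PP=n\), provided that all mean indices are positive and
that \(\Delta_y>1\) whenever \(\mu_y(1)\equiv n\pmod2\). Both exceptional
configurations treated below contain a closed characteristic of odd index with
mean index exactly one, so they fall outside that criterion. The lower bound
three in Theorem~\ref{thm:main} was obtained by Duan, Liu, Long, Qi, and
Wang~\cite{DLLQW} when no prime closed characteristic has Conley--Zehnder index
zero.

The proof uses the dual action functional in the form introduced for star-shaped
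hypersurfaces by Viterbo~\cite{Viterbo}. Its negative cone at period \(t\) has a
cohomology group, whose dimension over \(\F_p\) is bounded in \(t\) and does not
decrease when \(t\) is replaced by \(pt\). The maximal dimension is therefore
attained on arbitrarily long intervals. This maximum argument is due to
\c{C}ineli, Ginzburg, and G\"urel~\cite{CGG1,CGG2}, who apply it to symplectic
homology, following Shelukhin's use of the Smith inequality~\cite{Sh}. We use the
fact that equality in the Smith inequality makes the equivariant cohomology free.
The numbers \(C_j\) of good iterates of index \(j\) are then constant along long
stretches of each parity. The common index jump of Long and Zhu~\cite{LZ}, in the
form of the reflection formula~\cite[(4.3)]{FZ}, transports this information to
low degrees.

Under \textup{(H2)}, these identities and the nonnegativity of the Morse
remainder leave the ellipsoid pattern and two others. In both of the others,
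there is a closed characteristic \(z\) with \(\mu_z(m)=m\), and
\[
 (C_0,C_2)=(1,1)\qquad\text{or}\qquad(C_0,C_2)=(0,2).
\]
Both satisfy the Morse inequalities, so further arguments are required. In the
first case we concatenate a cycle carried by the iterate of index zero with a
cycle carried by a high iterate of the same orbit. The resulting cycle
contradicts freeness. This construction adapts the Chas--Sullivan
product~\cite{CS} and the index criterion of Goresky and Hingston~\cite{GH} for
nonvanishing level products. In the second case we compare coefficients in
\(\F_p\) and \(\Q\) at the period of \(z^p\). This shows that the Morse remainder
is positive in degree \(p\), whereas the count makes it zero.

Section~\ref{sec:prelim} sets up the dual functional and its cohomology.
Section~\ref{sec:free} constructs the long intervals, and
Section~\ref{sec:counting} derives the counting identities.
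Section~\ref{sec:obstructions} proves the two obstructions.
Section~\ref{sec:proof} completes the proofs and discusses their scope.

\noindent\emph{Notation.}
We write \(\N=\{1,2,\ldots\}\), \(\Z_m=\Z/m\Z\), and
\(\{x\}=x-\lfloor x\rfloor\). The distance from \(x\) to \(\Z\) is
\(\|x\|\). The letter \(p\) always denotes an odd prime, and the coefficient
field \(\F\) is \(\Q\) or \(\F_p\). We identify \(H^*(BS^1;\F)\) with \(\F[u]\),
where \(\deg u=2\).

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:obstructions}, the hypersurface
\(\Sigma\subset\R^{2n}\) is smooth, compact and star-shaped, it satisfies
\textup{(H1)}, and \(\PP\) is finite. The half-dimension \(n\ge2\) is arbitrary
unless it is specified. By Rabinowitz's theorem~\cite{Rab}, \(\PP\) is nonempty.
Put
\[
 q=\#\PP,\qquad T_*=\min_{y\in\PP}T_y,\qquad
 \Spec=\{mT_y:y\in\PP,\ m\in\N\}.
\]
The set \(\Spec\) is discrete. For \(\tau\in\Spec\), the symbols \(\tau^-\) and
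\(\tau^+\) denote positive numbers slightly smaller and slightly larger than
\(\tau\), so that \([\tau^-,\tau^+]\cap\Spec=\{\tau\}\).

\subsection{The iteration formula}\label{subsec:iteration}

By Long's iteration formula~\cite{Long,LongBook}, recalled in the nondegenerate
case in~\cite[\S2.1]{CGG3}, each \(y\in\PP\) determines integers \(A_y\) and
\(0\le\kappa_y\le n-1\), and irrational numbers
\(\alpha_{y,1},\ldots,\alpha_{y,\kappa_y}\in(0,1)\), such that
\begin{equation}\label{eq:iteration}
 \mu_y(m)=m\Delta_y+\sum_{i=1}^{\kappa_y}\bigl(1-2\{m\alpha_{y,i}\}\bigr),
 \qquad
 \Delta_y=A_y+2\sum_{i=1}^{\kappa_y}\alpha_{y,i}.
\end{equation}
In particular,
\begin{equation}\label{eq:error}
 |\mu_y(m)-m\Delta_y|<n-1,\qquad \mu_y(m)\equiv mA_y+\kappa_y\pmod2 .
\end{equation}
We call \(y\) \emph{alternating} if \(A_y\) is odd. This requires a negative real
eigenvalue of the return map, and hence \(\kappa_y<n-1\). The even iterates of an
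alternating orbit are \emph{bad}, and all other iterates are \emph{good}. Let
\(g_y\) be the density of the good iteration numbers. Thus \(g_y=1/2\) if \(y\)
is alternating and \(g_y=1\) otherwise. All good iterates of \(y\) have indices
of one parity, and we call \(y\) \emph{even} or \emph{odd} accordingly.

\subsection{The dual functional and its negative cone}\label{subsec:dual}

We use the dual action principle of~\cite{Viterbo}, with the finite-dimensional
reduction of~\cite{EkBook}; see also~\cite{LLW}. Consider a Hamiltonian
\[
 F(\theta,z)=a(\theta)H(z)+\tfrac12b(\theta)|z|^2,\qquad\theta\in\R/\Z,
\]
where \(a\) and \(b\) are nonnegative step functions. The Hessian of \(H\) is
bounded on \(\C^n\setminus\{0\}\). We may therefore choose \(K>0\),
\(K\notin2\pi\Z\), such that \(F_K=F+K|z|^2/2\) is strongly convex in \(z\). Let
\(F_K^*\) be its Legendre transform, and let \(A_K=(K-J\,d/d\theta)^{-1}\). This
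is a compact self-adjoint operator on \(L^2=L^2(\R/\Z,\C^n)\), with eigenvalue
\((K-2\pi j)^{-1}\) on the Fourier mode \(e^{-2\pi ij\theta}\C^n\). Define
\[
 \Psi(w)=\int_0^1\Bigl(F_K^*(\theta,w)-\tfrac12\langle A_Kw,w\rangle\Bigr)
 \,d\theta .
\]
The functional \(\Psi\) is positively homogeneous of degree two, and it decreases
when \(F\) increases. A point \(w\) is critical exactly when \(z=A_Kw\) solves
\(\dot z=J\nabla F(\theta,z)\). We call \(F\) \emph{regular} if zero is the only
critical point. By reparametrizing time, one sees that \(aH\) is regular whenever
\(\int a\) is positive and does not belong to \(\Spec\).

Let \(Z\) be the sum of the Fourier modes with \(|j|\le N\). For large \(N\), the
functional is strongly convex along \(Z^\perp\). Then
\[
 \psi(w)=\min_{v\in Z^\perp}\Psi(w+v),\qquad w\in Z,
\]
is a \(C^1\) function whose critical points correspond to those of \(\Psi\). Put
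\(\Omega=\{\psi<0\}\subset Z\). The orthogonal projection
\(\{\Psi<0\}\to\Omega\) has convex fibers and a continuous section given by the
minimizers. It is therefore a homotopy equivalence, and it commutes with the
inclusions obtained by increasing \(F\). If \(F\) is autonomous, all these objects
are equivariant under time translation.

If \(F\) is regular, Euler's identity shows that zero is a regular value of
\(\psi\) on the unit sphere of \(Z\). Hence the homotopy type of \((Z,\Omega)\) is
constant along a continuous family of regular Hamiltonians and allowed constants
\(K\), equivariantly so in the autonomous case. If \(F_s\le F_s'\) are two regular
families, the maps induced by \(\Omega_s\subset\Omega_s'\) are identified as well.
Indeed, on the unit sphere, for small \(\eta>0\) and \(s\) near \(s_0\),
\[
 \{\psi_{s_0}<-\eta\}\subset\Omega_s\subset\Omega'_s
 \subset\{\psi'_{s_0}<\eta\},
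\]
and the first and last inclusions are homotopy equivalences.

Now let \(K\) increase through \(2\pi j\). The quadratic term
\(-|w_j|^2/(2K-4\pi j)\) on the \(j\)-th mode changes from very positive to very
negative. The rest of \(\Psi\) has a uniformly Lipschitz gradient. For regular
\(F\), its restriction to \(w_j=0\) has no nonzero critical point at
\(K=2\pi j\), since such a point would again give a periodic solution. For \(K\)
near \(2\pi j\) we can thus replace \(w_j\) by \(sw_j\), \(0\le s\le1\), in the
rest of \(\Psi\) without creating nonzero critical points. It follows that the
passage suspends \((Z,\Omega)\) by the \(j\)-th mode, which is a complex
representation of real dimension \(2n\).

For \(t>0\), \(t\notin\Spec\), let \(\Omega_t\) be the negative cone of \(F=tH\).
Put \(d(K)=2n(\lfloor K/2\pi\rfloor+1)\) and
\[
 H^j(t)=H^{j+d(K)-n}(Z,\Omega_t;\F),\qquad
 \HH^j(t)=H^{j+d(K)-n}_{S^1}(Z,\Omega_t;\F).
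\]
By the Thom isomorphism, the graded vector space \(H(t)\) and the finitely
generated graded \(\F[u]\)-module \(\HH(t)\) do not depend, up to isomorphism, on
\(K\) or \(N\). They are locally constant in \(t\). Write
\[
 P_t(x)=\sum_j\dim H^j(t)\,x^j .
\]
For small \(t\), the Hamiltonian \(tH\) is joined through regular Hamiltonians to
\(t|z|^2/2\), whose dual functional is a quadratic form of index \(d(K)\).
Consequently, for \(0<t<T_*\), one has \(P_t=x^n\), and \(\HH(t)\) is free on one
generator of degree \(n\).

\subsection{Passing a period}\label{subsec:passing}

Fix \(\tau\in\Spec\). The reduced function \(\psi_t\) of \(tH\) satisfies
\(\partial_t\psi_t<0\) away from the origin. On the unit sphere, the sets
\(\Omega_t\) with \(t\) near \(\tau\) are therefore sublevel sets of a single
function, defined implicitly by \(\psi_t=0\). Its critical points at level
\(\tau\) form one circle for each iterate \(y^m\) with \(mT_y=\tau\). The function
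is \(C^2\) near these circles, and its Hessian there is a positive multiple of
that of \(\psi_\tau\).

The second variation of \(\Psi\) at a solution with linearized flow \(\gamma\) has
nullity \(\dim\ker(\gamma(1)-I)\) and index \(d(K)+i_1(\gamma)-n\), where \(i_1\)
is the Maslov-type index; see~\cite{Viterbo}, \cite[(2.15)]{LLW}, and~\cite{HL}.
In our case the null space is spanned by the radial direction and the direction
of time translation, and \(i_1(\gamma)=\mu_y(m)-1\). Each critical circle on the
sphere is thus nondegenerate, with index
\begin{equation}\label{eq:morse-index}
 \iota=\mu_y(m)-n-1+d(K).
\end{equation}
The part of the negative space fixed by the stabilizer \(\Z_m\) is a negative
space for \(y\) itself. A generator of \(\Z_m\) therefore acts on the orientation
by \((-1)^{\mu_y(m)-\mu_y(1)}\). Hence the negative bundle is orientable exactly
when \(y^m\) is good.

Up to equivariant homotopy, \(\Omega_{\tau^+}\) is obtained from
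\(\Omega_{\tau^-}\) by attaching the negative disk bundles. Put
\(\LL^j(\tau)=H^{j+d(K)-n}_{S^1}(\Omega_{\tau^+},\Omega_{\tau^-};\F)\). We obtain
an exact sequence of \(\F[u]\)-modules
\begin{equation}\label{eq:exact}
 \cdots\to\HH^j(\tau^+)\to\HH^j(\tau^-)\to\LL^j(\tau)
 \to\HH^{j+1}(\tau^+)\to\cdots .
\end{equation}
The summand of \(\LL(\tau)\) belonging to \(y^m\) is the cohomology of \(\Z_m\)
with coefficients in the orientation character, shifted by \(\mu_y(m)-1\). Since
\(p\) is odd, the possibilities are as follows.
\[
\begin{array}{l|l}
 \text{iterate } y^m & \text{summand of }\LL(\tau)\\ \hline
 \text{bad} & 0\\
 \text{good, } m\ne0\text{ in }\F & \F\text{ in degree }\mu_y(m)-1\\
 \text{good, } m=0\text{ in }\F &
   \text{free, with generators in degrees }\mu_y(m)-1,\ \mu_y(m)
\end{array}
\]
The sequence \eqref{eq:exact} has a nonequivariant counterpart. In it, a good
iterate contributes one dimension in each of the degrees \(\mu_y(m)-1\) and
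\(\mu_y(m)\), and a bad iterate contributes nothing. In particular,
\begin{equation}\label{eq:euler}
 P_t(-1)=(-1)^n\qquad\text{for all } t\notin\Spec .
\end{equation}

\section{Long intervals without torsion}\label{sec:free}

The first lemma is a variational counterpart of the uniform bound on bar lengths
in symplectic homology~\cite{GS}; compare~\cite[Theorem~C]{CGG2}. We prove it
directly, so that no comparison with Floer theory is needed.

\begin{lemma}\label{lem:bounded}
There are constants \(M,R\), independent of \(\F\), with the following
properties. For every positive \(t\notin\Spec\) one has \(P_t(1)\le M\). If also
\(t>R\), then every exponent occurring in \(P_t\) is within distance \(R\) of
\(t\Delta_y/T_y\) for some \(y\in\PP\).
\end{lemma}

\begin{proof}
Choose \(c>0\) with \(H\ge c|z|^2/2\). We claim that the restriction
\(H(t+D)\to H(t)\) vanishes whenever \(D\ge8\pi/c\) and \(t,t+D\notin\Spec\).

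Let \(I=[0,1/2]\). Let \(a_0\) be zero on \(I\) and equal to \(2t\) off \(I\), and
put \(a_1=a_0+2D\mathbf1_I\). Linear interpolation joins the ordered pair
\(tH\le(t+D)H\) to \(a_0H\le a_1H\) through ordered pairs of regular
Hamiltonians. With \(Q=16\pi\) we have
\[
 F_0:=a_0H\ \le\ F_1:=a_0H+\tfrac12Q\mathbf1_I|z|^2\ \le\ a_1H .
\]
It suffices to prove that the inclusion
\(\{\Psi_0<0\}\subset\{\Psi_1<0\}\) is null-homotopic, where \(\Psi_k\) is the
dual functional of \(F_k\) for a common large \(K\).

Choose three numbers \(\omega\in4\pi\Z\cap(K,K+Q)\). Let \(V\subset L^2\) be
spanned by the corresponding functions
\[
 e_{\omega,\xi}=\mathbf1_Ie^{i(\omega-K)\theta}\xi,\qquad\xi\in\C^n.
\]
Then \(\dim_\R V=6n\), and \(V\) is orthogonal to
\(E=\mathbf1_Ie^{-iK\theta}\C^n\). Direct differentiation gives
\[
 A_Ke_{\omega,\xi}
 =\omega^{-1}\bigl(e_{\omega,\xi}-\mathbf1_Ie^{-iK\theta}\xi\bigr);
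\]
the right side vanishes at both endpoints of \(I\). On \(I\) the Legendre
transform in \(\Psi_k\) is \(|w|^2/(2K+2kQ)\). Hence, for \(w\in V^\perp\) and
\(v\in V\),
\[
 \Psi_k(w+v)=\Psi_k(w)+\langle Bw,v\rangle+q_k(v),\qquad k=0,1 .
\]
The linear map \(B:V^\perp\to V\) is independent of \(k\). It factors through the
projection to \(E\), so its rank is at most \(2n\). The quadratic form \(q_k\) is
diagonal, with coefficients \(\frac12\bigl((K+kQ)^{-1}-\omega^{-1}\bigr)\). Thus
\(q_0\) is positive definite and \(q_1\) is negative definite.

For fixed \(w\), the minimizer of \(\Psi_0(w+v)\) in \(v\) lies in a subspace
\(V_1\subset V\) of dimension at most \(2n\) that does not depend on \(w\). Moving
\(v\) linearly to this minimizer deforms \(\{\Psi_0<0\}\), within itself, into
\(V^\perp\oplus V_1\). Since \(6n>4n\), there is a nonzero \(e\in V\) which is
orthogonal to the image of \(B\) and \(q_1\)-orthogonal to \(V_1\). If
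\(w'\in V^\perp\oplus V_1\) and \(\Psi_0(w')<0\), then
\[
 \Psi_1\bigl((1-s)w'+se\bigr)=(1-s)^2\Psi_1(w')+s^2q_1(e)<0
 \qquad(0\le s\le1).
\]
This contracts the image to \(e\) and proves the claim.

Put \(D_1=8\pi/c+1\). For \(t>D_1\), choose \(D\in[D_1-1,D_1]\) with
\(t-D\notin\Spec\). By the claim, \(H(t)\) is a quotient of the cohomology of
\((\Omega_t,\Omega_{t-D})\), shifted by one degree. Section~\ref{subsec:passing}
then gives the coefficientwise inequality
\[
 P_t(x)\le\sum_{t-D_1<mT_y<t}\bigl(x^{\mu_y(m)}+x^{\mu_y(m)+1}\bigr).
\]
The number of terms is bounded independently of \(t\), and \eqref{eq:error}
locates their exponents. Only finitely many periods lie below \(D_1\), so
\(P_t(1)\) is bounded in that range too.
\end{proof}

For \(\F=\F_p\), write \(b_p(t)=P_t(1)\) and \(\beta_p=\max_tb_p(t)\le M\).
Sweeping a cycle by the circle action defines an operator \(\delta\) of degree
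one on the homology of \((Z,\Omega_t)\), or equivalently on the reduced homology
of \(\Omega_t\).

\begin{lemma}\label{lem:smith}
Let \(\F=\F_p\) and \(t\notin\Spec\). Decompose \(\HH(t)\) into cyclic graded
\(\F_p[u]\)-modules, and let \(\nu\) be the number of torsion summands. Then
\begin{equation}\label{eq:smith}
 \rank\HH(t)=b_p(t/p),\qquad b_p(t)=b_p(t/p)+2\nu .
\end{equation}
If \(\HH(t)\) is free, its Hilbert series is \(P_t(x)/(1-x^2)\), and
\(\delta=0\). If \(t<pT_*\), every homogeneous element of \(\HH(t)\) whose degree
is not in \(n+2\Z_{\ge0}\) is torsion.
\end{lemma}

\begin{proof}
Substitute \(w(\theta)=p\,v(p\theta)\). On the \(\Z_p\)-fixed subspace, the
functional with parameters \((t,K)\) becomes \(p\) times the functional with
parameters \((t/p,K/p)\). The reduction commutes with passage to fixed points,
because the minimizers are unique. The localization
theorem~\cite[Ch.~III]{tD} now shows that \(H^*_{\Z_p}(Z,\Omega_t;\F_p)\) has
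rank \(2b_p(t/p)\) over \(\F_p[u]\). On the other hand, the \(\Z_p\)-Borel
construction is a circle bundle over the \(S^1\)-Borel construction with Euler
class \(pu=0\). The same rank is therefore \(2\rank\HH(t)\).

The Gysin sequence gives
\[
 0\to(\HH(t)/u\HH(t))^j\to H^j(t)\to(\ker u)^{j-1}\to0 .
\]
A free summand contributes one dimension to \(H(t)\), and a torsion summand
contributes two. This proves \eqref{eq:smith} and the formula for the Hilbert
series. The dual of \(\delta\) factors through \(H^j(t)\to(\ker u)^{j-1}\), so it
vanishes when \(\HH(t)\) is free.

Finally, all modules \(\LL(\tau)\) with \(\tau<pT_*\) are torsion. For
\(t<pT_*\) and small \(t'>0\), the restriction \(\HH(t)\to\HH(t')\) therefore has
torsion kernel. Its target is concentrated in the degrees \(n+2\Z_{\ge0}\).
\end{proof}

We call an interval \(I\subset(0,\infty)\) \emph{\(p\)-free} if it is disjoint
from \(p\Spec\) and \(\HH(t)\) is a free \(\F_p[u]\)-module for every
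\(t\in I\setminus\Spec\).

\begin{lemma}\label{lem:intervals}
For every \(p\) there are \(p\)-free intervals of length \(pT_*/(2q+2)\),
arbitrarily far from the origin, with endpoints outside \(\Spec\). If \(s<s'\)
lie in one \(p\)-free interval and not in \(\Spec\), then over \(\F_p\)
\begin{equation}\label{eq:motion}
 P_{s'}(x)-P_s(x)
 =(x-x^{-1})\sum_{\substack{y^m\ \mathrm{good}\\ s<mT_y<s'}}x^{\mu_y(m)} .
\end{equation}
\end{lemma}

\begin{proof}
Choose an open interval \(I_0\), disjoint from \(\Spec\), on which
\(b_p=\beta_p\). If \(j\ge1\) and \(t\in p^jI_0\setminus\Spec\), then
\eqref{eq:smith} and maximality give \(b_p(t)=b_p(t/p)=\beta_p\). Thus \(\HH(t)\)
is free. For large \(j\), the interval \(p^jI_0\) contains an open interval of
length \(pT_*\). The latter meets \(p\Spec\) in at most \(q\) points, and the
first assertion follows.

If \(\tau\in\Spec\) lies between \(s\) and \(s'\), then \(\LL(\tau)\) is torsion
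and \(\HH(\tau^+)\) is free. The connecting map in \eqref{eq:exact} vanishes, and
\begin{equation}\label{eq:short}
 0\to\HH(\tau^+)\to\HH(\tau^-)\to\LL(\tau)\to0
\end{equation}
is exact. Taking Hilbert series and multiplying by \(1-x^2\) gives
\eqref{eq:motion} for \(s=\tau^-\) and \(s'=\tau^+\). Now sum over \(\tau\).
\end{proof}

\section{Morse coefficients and a common index jump}\label{sec:counting}

Divide \(\PP\) into \emph{classes} by putting two orbits together when they have
the same parity and the same ratio \(\Delta_y/T_y\). For a class \(\CC\), let
\(c_j(\CC)\) be the number of good iterates of index \(j\) of orbits in \(\CC\).
The Morse coefficient \(C_j\) is the sum of \(c_j(\CC)\) over all classes.

\subsection{Counting within a class}

\begin{lemma}\label{lem:classes}
Every mean index is positive. For each class \(\CC\), the number
\[
 r(\CC)=2\sum_{y\in\CC}\frac{g_y}{\Delta_y}
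\]
is a positive integer. Let \(r_{\mathrm{ev}}\) and \(r_{\mathrm{od}}\) be the sums
of these integers over the even and the odd classes. Then
\begin{equation}\label{eq:r}
 r_{\mathrm{ev}}-r_{\mathrm{od}}=(-1)^{n+1},\qquad
 \beta_p=r_{\mathrm{ev}}+r_{\mathrm{od}}\quad\text{for all large }p .
\end{equation}
Moreover, there are arbitrarily long intervals of integers, arbitrarily far to
the right, on which \(c_j(\CC)=r(\CC)\) for every \(j\) of the parity of \(\CC\).
\end{lemma}

\begin{proof}
Take a \(p\)-free interval \([t_0,t_1]\) as in Lemma~\ref{lem:intervals}. Choose
it so far out that the \((R+n)\)-neighborhoods of the sets
\(\sigma\cdot[t_0,t_1]\), for the distinct ratios \(\sigma=\Delta_y/T_y\), are
disjoint.

Fix one such ratio \(\sigma\) and a parity \(\epsilon\). Let \(\CC\) be the set of
orbits with this ratio and parity, which for the moment may be empty. Let
\(P_t^{\CC}\) consist of the terms of \(P_t\) whose exponents are near
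\(\sigma t\) and have parity opposite to \(\epsilon\). By
Lemma~\ref{lem:bounded}, these polynomials add up to \(P_t\). By
\eqref{eq:error}, the identity \eqref{eq:motion} holds for \(P_t^{\CC}\), with the
sum restricted to \(y\in\CC\).

At \(x=1\), this identity shows that \(r=P_t^{\CC}(1)\) is constant on
\([t_0,t_1]\setminus\Spec\). Its derivative at \(x=1\) gives
\[
 (P^{\CC}_{t_1})'(1)-(P^{\CC}_{t_0})'(1)
 =2(t_1-t_0)\sum_{y\in\CC}\frac{g_y}{T_y}+O(1).
\]
Lemma~\ref{lem:bounded} also gives \(|(P^{\CC}_t)'(1)-r\sigma t|\le MR\). The
error terms do not depend on \(p\), and \(t_1-t_0\) is proportional to \(p\).
Hence
\[
 r\sigma=2\sum_{y\in\CC}\frac{g_y}{T_y}+O(1/p).
\]
Since \(r\) is an integer between \(0\) and \(M\), the error vanishes for large
\(p\). For nonempty \(\CC\) we conclude that \(\sigma>0\) and \(r=r(\CC)\ge1\).
Thus every ratio is positive, and \(r=0\) when \(\CC\) is empty. Evaluating
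\(P_t\) at \(-1\) and at \(1\), and using \eqref{eq:euler}, proves \eqref{eq:r}.

Let \(j\) have parity \(\epsilon\) and satisfy
\(\sigma t_0+R+n<j<\sigma t_1-R-n\). Every iterate counted by \(c_j(\CC)\) has
period in \((t_0,t_1)\). Sum the coefficients in degrees less than \(j\) on both
sides of \eqref{eq:motion} for \(P^{\CC}\), with \(s=t_0\) and \(s'=t_1\). The
left side gives \(-r(\CC)\), and the right side telescopes to \(-c_j(\CC)\). The
length of this range of \(j\) tends to infinity with \(p\).
\end{proof}

The exclusion of negative mean indices in Lemma~\ref{lem:classes} is due to
\c{C}ineli, Ginzburg, and G\"urel~\cite[Theorem~B]{CGG2}.

We next move the constant counts to low degrees. We use the following elementary
fact twice. If an open subset of a torus meets the closed subgroup generated by
an element \(v\), then the integers \(N\in\N\) for which \(Nv\) lies in that
subset form an infinite set with bounded gaps.

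\begin{lemma}\label{lem:reflection}
Let \(\CC\) be a class and let \(\eta>0\). There are positive even integers
\(k_y\), \(y\in\CC\), and real numbers \(e_{y,i}\equiv k_y\alpha_{y,i}\pmod1\)
with \(0<|e_{y,i}|<\eta\), for which the following holds. Put
\[
 s_y=\sum_{i=1}^{\kappa_y}\sgn e_{y,i},\qquad
 Z_j(\CC)=\#\{y\in\CC:y\text{ is not alternating and }s_y=j\}.
\]
Then, for every \(j\) of the parity of \(\CC\),
\begin{equation}\label{eq:reflection}
 c_j(\CC)+c_{-j}(\CC)+Z_j(\CC)=r(\CC).
\end{equation}
\end{lemma}

\begin{proof}
We follow the construction of common index jumps in~\cite[Lemma~3.1]{FZ}. Fix
\(j_0\ge n\), and choose \(L\in\N\) with \(L\Delta_y>j_0+n\) for all \(y\in\CC\).
For small \(\varepsilon>0\), consider the large integers \(N\) such that
\[
 \|N/\Delta_y\|<\varepsilon,\qquad
 \|2N\alpha_{y,i}/\Delta_y\|<\varepsilon
 \qquad(y\in\CC,\ 1\le i\le\kappa_y).
\]
They have bounded gaps. Put \(d=2N\), and let \(k_y\) be twice the integer nearest
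to \(N/\Delta_y\). Then \(|k_y\Delta_y-d|<2\varepsilon\Delta_y\), and
\(k_y\alpha_{y,i}\equiv e_{y,i}\pmod1\) with \(0<|e_{y,i}|<3\varepsilon\).

Take \(3\varepsilon\) smaller than \(\eta\) and than all the numbers
\(\|\ell\alpha_{y,i}\|\), \(1\le\ell\le L\). By \eqref{eq:iteration}, the
identities
\[
 \mu_y(k_y\pm\ell)=d\pm\mu_y(\ell)\quad(1\le\ell\le L),\qquad
 \mu_y(k_y)=d+s_y
\]
hold up to an error \(O(\varepsilon)\). All their terms are integers, so they are
exact when \(\varepsilon\) is small.

Let \(|j|\le j_0\). By \eqref{eq:error}, an iterate \(y^m\) of index \(d+j\) has
\(|m-k_y|<L\), and an iterate \(y^\ell\) of index \(\pm j\) has \(\ell<L\). Since
\(k_y\) is even, \(y^{k_y\pm\ell}\) is good exactly when \(y^\ell\) is good, and
\(y^{k_y}\) is good exactly when \(y\) is not alternating. Separating the cases
\(m>k_y\), \(m<k_y\), and \(m=k_y\) gives the reflection
formula~\cite[(4.3)]{FZ} for the class \(\CC\):
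\[
 c_{d+j}(\CC)=c_j(\CC)+c_{-j}(\CC)+Z_j(\CC).
\]
Because the centers \(d\) have bounded gaps, we may place \([d-j_0,d+j_0]\) inside
one of the intervals of Lemma~\ref{lem:classes}. This proves
\eqref{eq:reflection} for \(|j|\le j_0\).

Keep the data obtained for \(j_0=n\). For \(|j|\ge n\), the term \(Z_j(\CC)\)
vanishes for every choice of data. The remaining cases therefore follow by
repeating the argument with larger \(j_0\).
\end{proof}

\begin{lemma}\label{lem:single}
Let \(n=3\). If a class \(\CC\) consists of a single orbit \(y\), then
\(r(\CC)=1\). If this orbit is odd, then \(\mu_y(m)=m\) for all \(m\).
\end{lemma}

\begin{proof}
Write \(r=r(\CC)\). Since \(\Delta_y=2g_y/r\) is rational, \eqref{eq:iteration}
shows that \(\kappa_y\ne1\). If \(\kappa_y=0\), then \(\mu_y(m)=m\Delta_y\) and
\(\Delta_y=A_y\) is a positive integer. Integrality of \(2g_y/\Delta_y\) forces
\(\Delta_y=2\) when \(A_y\) is even and \(\Delta_y=1\) when \(A_y\) is odd. In both
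cases \(r=1\).

Suppose that \(\kappa_y=2\). Then \(y\) is even and not alternating, so
\(\Delta_y=2/r\) and \(\alpha_{y,1}+\alpha_{y,2}\equiv1/r\pmod1\). With
\(\alpha=\alpha_{y,1}\), formula \eqref{eq:iteration} becomes
\[
 \mu_y(m)=\begin{cases}
 2\lfloor m/r\rfloor+2,&\{m\alpha\}<\{m/r\},\\
 2\lfloor m/r\rfloor,&\text{otherwise}.
 \end{cases}
\]
Define a step function on \(\R/\Z\) by
\[
 f(\theta)=\#\bigl\{k:1\le k\le r-1,\ \{\theta+k\alpha\}<k/r\bigr\}.
\]
For \(j\ge1\) we obtain
\(c_{2j}(\CC)=r-f(jr\alpha)+f((j-1)r\alpha)\). By \eqref{eq:reflection}, the left
side equals \(r\) for all large \(j\). Thus \(f\) is constant on a dense set, and
its one-sided limits agree at every point.

If \(r\ge2\), the term \(k=1\) jumps upward at \(\theta=-\alpha\). The downward
jumps occur at the points \(k/r-k\alpha\), \(1\le k\le r-1\). None of them equals
\(-\alpha\) modulo one, because \(\alpha\) is irrational and \(1/r\notin\Z\). This
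contradiction shows that \(r=1\).
\end{proof}

\subsection{The Morse remainder}

Take \(\F=\Q\). Let \(U_j(\tau)\) be the rank of the connecting map
\(\LL^{j-1}(\tau)\to\HH^j(\tau^+)\) in \eqref{eq:exact}, and put
\(U_j=\sum_{\tau\in\Spec}U_j(\tau)\). Since the mean indices are positive, the sum
is finite, and \(0\le U_j\le C_j\). Exactness gives
\[
 \dim\HH^{j-1}(\tau^+)-\dim\HH^{j-1}(\tau^-)
 =U_{j-1}(\tau)+U_j(\tau)-\dim\LL^{j-1}(\tau).
\]
In particular, by induction on \(j\), these ranks do not depend on \(K\). For
fixed \(j\) and large \(t\), Lemma~\ref{lem:bounded} shows that \(H^i(t)=0\) for
all \(i<j\), and hence that \(\HH^{j-1}(t)=0\). Summing over \(\tau\), we recover
the Morse relation of~\cite{Viterbo,LLW}:
\begin{equation}\label{eq:morse}
 C_j=B_j+U_j+U_{j-1},\qquad
 B_j=\begin{cases}1,&j\in n+1+2\Z_{\ge0},\\0,&\text{otherwise}.\end{cases}
\end{equation}
We shall need the description of \(U_j\) as a sum of ranks, as well as its
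nonnegativity.

\section{Two obstructions}\label{sec:obstructions}

\subsection{Concatenation of cycles}

\begin{lemma}\label{lem:product}
Let \(y\in\PP\) be non-alternating, and let \(k,\ell\in\N\) satisfy
\begin{equation}\label{eq:additive}
 \mu_y(k+\ell)=\mu_y(k)+\mu_y(\ell)-(n-1).
\end{equation}
Suppose that \(kT_y\) and \((k+\ell)T_y\) are interior points of a \(p\)-free
interval. Then, over \(\F_p\),
\[
 H^{\mu_y(\ell)-1}\bigl((\ell T_y)^-\bigr)\ne0 .
\]
\end{lemma}

\begin{proof}
Suppose that this group vanishes. Write \(T=T_y\). Below, \(m\) ranges over
\(k,\ell,k+\ell\), and all chains have coefficients in \(\F_p\).

\smallskip
\noindent\emph{A local form of the functional.}
Choose \(\rho\) so that \(\rho T/2\pi\) is slightly larger than a large integer.
Then \(G=H+\rho|z|^2/2\) is strongly convex, the numbers \(K_m=\rho mT\) are not
in \(2\pi\Z\), and
\[
 d(K_k)+d(K_\ell)=d(K_{k+\ell})+2n .
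\]
On \(\Lambda_m=W^{1,2}(\R/mT\Z,\C^n)\) define
\[
 \Phi_m(z)=\int_0^{mT}\Bigl(G^*(\rho z-J\dot z)
       -\tfrac12\langle\rho z-J\dot z,z\rangle\Bigr)\,dt .
\]
The linear isomorphism \(z\mapsto w\) given by
\(w(\theta)=mT(\rho z-J\dot z)(mT\theta)\) identifies \(\Phi_m\) with the dual
functional of \(mTH\) for the constant \(K_m\). The loop \(y^m\) is a critical
point of value zero. Let \(Q_m\) be the second variation there and \(\iota_m\) its
index. We may assume that every \(\iota_m\) is at least two. By
\eqref{eq:morse-index} and \eqref{eq:additive},
\begin{equation}\label{eq:dimension}
 \iota_k+\iota_\ell+2-2n=\iota_{k+\ell}.
\end{equation}
The open cone \(N_m=\{\Phi_m<0\}\) is the increasing union of the negative cones
at the periods \(t<mT\). It is therefore equivariantly homotopy equivalent to
\(\Omega_{(mT)^-}\).

Choose a \(\Z_m\)-invariant maximal negative subspace \(E_m\) of \(Q_m\)
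consisting of smooth loops. Let \(D_m\) be a small disk in \(y^m+E_m\) centered at
\(y^m\), so that \(D_m\setminus\{y^m\}\subset N_m\). The time translates of
\(D_m\) form a disk bundle \(\widehat D_m\) over the critical circle, which is
orientable because \(y^m\) is good. The classes of \(D_m\) and \(\widehat D_m\)
are the two generators contributed by \(y^m\) to the homology of
\((\Omega_{(mT)^+},\Omega_{(mT)^-})\), and
\begin{equation}\label{eq:sweep}
 \delta[D_m]=\pm m[\widehat D_m].
\end{equation}

\smallskip
\noindent\emph{Two cycles.}
The class of \(\partial D_\ell\) lies in \(\widetilde H_{\iota_\ell-1}(N_\ell)\),
which is dual to the group assumed to vanish. Hence there is a cycle
\[
 a_\ell=D_\ell+(\text{a chain in }N_\ell).
\]
Neither \(k\) nor \(k+\ell\) is divisible by \(p\), since a \(p\)-free interval
avoids \(p\Spec\). By Lemma~\ref{lem:smith}, \(\delta\) vanishes on the reduced
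homology of \(N_k\). Taking boundaries in \eqref{eq:sweep} shows that
\(\partial\widehat D_k\) bounds in \(N_k\). Hence there is also a cycle
\[
 a_k=\widehat D_k+(\text{a chain in }N_k).
\]

\smallskip
\noindent\emph{Their concatenation.}
Let \(a\) be the join of \(a_k\) and \(a_\ell\) in
\(\Lambda_k\oplus\Lambda_\ell\), formed by the points \(((1-s)z,sz')\) with \(z\)
in \(a_k\), \(z'\) in \(a_\ell\), and \(0\le s\le1\). It is a cycle of dimension
\(\iota_k+\iota_\ell+2\). Put
\[
 X=\{(z,z')\in\Lambda_k\oplus\Lambda_\ell:z(0)=z'(0)\}.
\]
This subspace has codimension \(2n\). Concatenation of loops is an injective
linear map \(X\to\Lambda_{k+\ell}\). Because the integrand of \(\Phi_m\) is local,
this map pulls back \(\Phi_{k+\ell}\) to \(\Phi_k\oplus\Phi_\ell\), and
\(Q_{k+\ell}\) to \(Q=Q_k\oplus Q_\ell\).

On \(a\) one has \(\Phi_k\oplus\Phi_\ell\le0\). Equality holds only at the points
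\(((1-s)y^k(\cdot+t),sy^\ell)\). Such a point belongs to \(X\) when
\((1-s)y(t)=sy(0)\). Since \(\Sigma\) meets each ray once, this forces \(s=1/2\)
and \(t\in T\Z\). Thus the only point of \(a\cap X\) at which the functional is
not negative is \(x_0=\frac12(y^k,y^\ell)\).

Near \(x_0\), the cycle \(a\) is a smooth sheet with tangent space
\[
 W=E_k\oplus E_\ell\oplus\R(\dot y^k,0)\oplus\R(-y^k,y^\ell).
\]
The form \(Q\) is negative semidefinite on \(W\), and its null space there is the
sum of the last two summands. This null space meets \(X\) only in zero, because
\(\dot y(0)\) and \(y(0)\) are linearly independent. So \(Q\) is negative definite
on \(W\cap X\), and \(\dim(W\cap X)\le\iota_{k+\ell}\). On the other hand,
\eqref{eq:dimension} gives
\[
 \dim(W\cap X)\ge\dim W-2n=\iota_{k+\ell}.
\]
Equality follows. Hence \(a\) is transverse to \(X\) at \(x_0\), and concatenation
carries \(W\cap X\) onto a maximal negative subspace of \(Q_{k+\ell}\).

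Perturb \(a\) slightly, outside a neighborhood of \(x_0\), to make it transverse to
\(X\). Outside that neighborhood the original intersection is a compact subset of
the open set \(\{\Phi_k\oplus\Phi_\ell<0\}\), so the perturbed intersection stays
in this set. Concatenating and multiplying by two, we obtain a cycle
\[
 a'=D'+(\text{a chain in }N_{k+\ell}).
\]
Here \(D'\) is a disk through \(y^{k+\ell}\), tangent to a maximal negative
subspace, with \(D'\setminus\{y^{k+\ell}\}\subset N_{k+\ell}\). Projection to the
finite-dimensional reduction takes this tangent space isomorphically onto a
maximal negative subspace of the reduced Hessian. By the Morse--Bott lemma,
\([D']=\pm[D_{k+\ell}]\).

Put \(\tau=(k+\ell)T\). The cycle \(a'\) defines a homology class of
\(\Omega_{\tau^+}\). By \eqref{eq:sweep}, the image of \(\delta[a']\) in the
homology of \((\Omega_{\tau^+},\Omega_{\tau^-})\) is
\(\pm(k+\ell)[\widehat D_{k+\ell}]\ne0\). But \(\HH(\tau^+)\) is free, so
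\(\delta[a']=0\) by Lemma~\ref{lem:smith}. This contradiction proves the lemma.
\end{proof}

\subsection{An iterate of prime order}

\begin{lemma}\label{lem:prime}
Let \(n=3\). Suppose that \(z\) is the only odd element of \(\PP\), that
\(\mu_z(m)=m\) for all \(m\), and that \(T_z<T_y\) for every other \(y\in\PP\). If
\(\beta_p=3\) for all large \(p\), then \(U_p\ge1\) for all large primes \(p\).
\end{lemma}

\begin{proof}
Let \(T'\) be the smallest element of \(\Spec\) larger than \(T_z\). For
\(t<T_z\) we have \(P_t=x^3\). The relative cohomology at \(T_z\) lies in degrees
zero and one, so the nonequivariant exact sequence gives
\(P_t=x+x^2+x^3\) for \(T_z<t<T'\).

Take \(p\) so large that \(\beta_p=3\), that \((p+2)T_z<pT'\), and that \(z^p\) is
the only iterate of period \(\tau=pT_z\). The last condition excludes only
finitely many primes. Indeed, if \(pT_z=mT_y\) with \(y\ne z\), then \(m<p\), and
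\(p\) is the numerator of \(T_y/T_z\) in lowest terms.

Work first over \(\F_p\). For \(t\in(\tau,pT')\setminus\Spec\) we have
\(b_p(t/p)=3=\beta_p\), so \(\HH(t)\) is free by \eqref{eq:smith}. Thus
\((\tau,pT')\) is \(p\)-free. On this interval \(P_t(1)=3\) and \(P_t(-1)=-1\), so
\(P_t\) has exactly one term of even degree. By \eqref{eq:motion}, this term is
unaffected by iterates of even index. The first good iterate of odd index after
\(z^p\) is \(z^{p+2}\), and passing it subtracts \(x^{p+1}\). Since coefficients
remain nonnegative, the even term of \(P_{\tau^+}\) is \(x^{p+1}\). The only even
generator of the free module \(\HH(\tau^+)\) therefore has degree \(p+1\), and
\[
 \HH^{p-1}(\tau^+)=0 .
\]
By \eqref{eq:exact}, \(\HH^{p-1}(\tau^-)\) injects into \(\LL(\tau)\). The latter
module is free, because it is contributed by \(z^p\) alone. However,
\(\tau^-<pT_*\) and \(p-1\) is even, so every element of \(\HH^{p-1}(\tau^-)\) is
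torsion by Lemma~\ref{lem:smith}. Hence \(\HH^{p-1}(\tau^-)=0\) over \(\F_p\).

The integral equivariant cohomology is finitely generated in each degree. By the
universal coefficient theorem, \(\HH^{p-1}(\tau^-)\) vanishes over \(\Q\) as well.
The rational connecting map \(\LL^{p-1}(\tau)=\Q\to\HH^p(\tau^+)\) is then
injective. Thus \(U_p\ge U_p(\tau)=1\).
\end{proof}

\section{Ellipticity at the minimal orbit count}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:indices}]
Here \(n=3\) and \(q\le3\). By Lemma~\ref{lem:classes} and \eqref{eq:error}, every
index is at least \(-1\), and \(r_{\mathrm{ev}}=r_{\mathrm{od}}+1\). Let \(Z_j\) be
the sum of the numbers \(Z_j(\CC)\) over the even classes. Summing
\eqref{eq:reflection} gives
\begin{equation}\label{eq:even-count}
 C_j+C_{-j}+Z_j=r_{\mathrm{ev}}\qquad(j\text{ even}).
\end{equation}
One has \(Z_j=0\) for \(|j|>2\), and \(Z_{-2}+Z_0+Z_2\) is the number of even
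non-alternating orbits. By \eqref{eq:even-count}, the numbers \(Z_j\) do not
depend on the data chosen in Lemma~\ref{lem:reflection}.

\smallskip
\noindent\emph{Reduction to two configurations.}
Suppose that there is an odd orbit. Then \(r_{\mathrm{ev}}\ge2\), so
Lemma~\ref{lem:single} shows that there are at least two even orbits. Since
\(q\le3\), there are exactly two even orbits and one odd orbit \(z\).
Lemma~\ref{lem:single} and \eqref{eq:r} give
\[
 \mu_z(m)=m,\qquad r_{\mathrm{od}}=1,\qquad r_{\mathrm{ev}}=2,\qquad
 \beta_p=3\quad\text{for large }p .
\]
Thus \(C_j=0\) for \(j<0\), \(C_j=1\) for odd \(j\ge1\), and \(C_j=2\) for even
\(j\ge4\). In the remaining degrees, \eqref{eq:even-count} reads
\[
 Z_0=2-2C_0,\qquad Z_2=Z_{-2}=2-C_2 .
\]
These numbers are nonnegative and \(Z_{-2}+Z_0+Z_2\le2\). Hence \((C_0,C_2)\) is
\((1,1)\), \((0,2)\), or \((1,2)\). The Morse relation \eqref{eq:morse} gives
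\[
 U_0=C_0,\quad U_1=1-C_0,\quad U_2=C_0+C_2-1,\quad U_3=2-C_0-C_2 .
\]
Since \(U_3\ge0\), the pair \((1,2)\) is impossible. For the other two pairs
\(U_3=0\), and induction in \eqref{eq:morse} yields
\begin{equation}\label{eq:odd-remainder}
 U_j=0\qquad\text{for every odd }j\ge3 .
\end{equation}

\smallskip
\noindent\emph{The case \((C_0,C_2)=(1,1)\).}
Let \(y^\ell\) be the good iterate of index zero. Since \(Z_2=Z_{-2}=1\), both
even orbits are non-alternating and have offset \(\pm2\) for every choice of data
in Lemma~\ref{lem:reflection}. In particular \(\kappa_y=2\). Apply that lemma with
\[
 0<\eta<\min_{i=1,2}\bigl(1-\{\ell\alpha_{y,i}\}\bigr).
\]
The numbers \(e_{y,1}\) and \(e_{y,2}\) have the same sign. The closed subgroup of
\((\R/\Z)^2\) generated by \((\alpha_{y,1},\alpha_{y,2})\) contains
\(\pm(e_{y,1},e_{y,2})\), and so it meets \((0,\eta)^2\). The integers \(k\) with
\(\{k\alpha_{y,i}\}<\eta\) for \(i=1,2\) therefore have bounded gaps. For each of
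them,
\[
 \{(k+\ell)\alpha_{y,i}\}=\{k\alpha_{y,i}\}+\{\ell\alpha_{y,i}\},
\]
and \eqref{eq:iteration} gives \(\mu_y(k+\ell)=\mu_y(k)+\mu_y(\ell)-2\).

For large \(p\), Lemma~\ref{lem:intervals} allows us to choose such a \(k\) with
\(kT_y\) and \((k+\ell)T_y\) in the interior of a \(p\)-free interval. By
Lemma~\ref{lem:product}, \(H^{-1}((\ell T_y)^-)\ne0\). According to
Section~\ref{subsec:passing}, this requires a good iterate of index \(-1\) or
\(-2\). There is none, so this case does not occur.

\smallskip
\noindent\emph{The case \((C_0,C_2)=(0,2)\).}
Denote the even orbits by \(y\) and \(y'\), with \(T_y\le T_{y'}\). Since
\(Z_0=2\), neither is alternating, and \(1/\Delta_y+1/\Delta_{y'}=1\). If they lie
in different classes, both mean indices equal two by Lemma~\ref{lem:single}. If
they lie in one class, then \(\Delta_y\le\Delta_{y'}\). In either case
\(\Delta_y\le2\). By \eqref{eq:error}, the even integer \(\mu_y(1)\) is zero or
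two. As \(C_0=0\), it equals two.

We claim that \(T_z<T_y\). Suppose instead that \(T_y\le T_z\), and work over
\(\F_p\) with \(p\) large. Apart from \(z\), all good iterates of period at most
\(T_z\) have even index at least two. By \eqref{eq:exact}, \(\HH^j(t)=0\) for
\(j\le1\) and \(t<T_z\). The connecting map at \(T_z\) is therefore injective on
the summand of \(z\), and \(\HH^1(T_z^+)\ne0\). Likewise the summand of \(y\)
injects into \(\HH^2(T_y^+)\). The restriction
\(\HH^2(T_z^+)\to\HH^2(T_y^+)\) is surjective, because no good iterate of index
three has period at most \(T_z\). Hence \(\HH^2(T_z^+)\ne0\). By
Lemma~\ref{lem:smith}, the elements of degrees one and two are torsion. Their
parities differ, so \(\HH(T_z^+)\) has at least two torsion summands. Now
\eqref{eq:smith} gives \(b_p(T_z^+)\ge5\), contrary to \(\beta_p=3\). This proves
the claim.

Lemma~\ref{lem:prime} now gives \(U_p\ge1\) for large primes \(p\), which
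contradicts \eqref{eq:odd-remainder}. This case does not occur either.

\smallskip
\noindent\emph{The indices.}
We have shown that every orbit is even. Thus \(r_{\mathrm{ev}}=1\) and \(C_j=0\)
for all odd \(j\). By \eqref{eq:morse}, all \(U_j\) vanish and \(C_j=B_j\).
Equation \eqref{eq:even-count} gives \(Z_{-2}=Z_0=Z_2=1\). Hence \(q=3\), no orbit
is alternating, and every iterate is good.

For large \(p\) we have \(\beta_p=1\). By \eqref{eq:smith}, \(\HH(t)\) is then free
of rank one over \(\F_p[u]\), and \((0,pT_*)\) is \(p\)-free. For a period \(\tau\)
in this interval, \eqref{eq:short} presents \(\LL(\tau)\) as a quotient of a
cyclic module. Since \(u\) annihilates \(\LL(\tau)\), it is one-dimensional. So
exactly one iterate has period \(\tau\), and the degree of the generator increases
by two at \(\tau\). As \(p\) is arbitrarily large, this holds for all
\(\tau\in\Spec\). The ratios of the least periods are therefore irrational, and
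\[
 P_t=x^{3+2\sum_j\lfloor t/T_j\rfloor}\qquad(t<pT_*).
\]
By \eqref{eq:motion}, the exponent just after \(t=mT_i\) is \(\mu_{y_i}(m)+1\).
This is \eqref{eq:ellipsoid}, and it gives \(\mu_{y_i}(m)\ge4\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:indices}, there are three prime closed characteristics and
the flow is dynamically convex. The statements on ellipticity follow from
Theorem~\ref{thm:CGG}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
If there were at most three prime closed characteristics, all closed
characteristics would be elliptic by Theorem~\ref{thm:main}, and all indices would
be at least four by Theorem~\ref{thm:indices}.
\end{proof}

\begin{example}[Realization of the periods]\label{ex:ellipsoid}
Given positive numbers \(T_1,T_2,T_3\) with pairwise irrational ratios, take
\(H=\pi\sum_j|z_j|^2/T_j\). The flow multiplies \(z_j\) by \(e^{2\pi it/T_j}\).
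Its prime closed characteristics are the three coordinate circles, with periods
\(T_j\). The return map of the \(k\)-th circle is the sum of the rotations through
the angles \(2\pi T_k/T_j\), \(j\ne k\). Thus \textup{(H1)} and \textup{(H2)} hold,
and Theorem~\ref{thm:indices} describes exactly the periods and indices that occur
under these hypotheses.
\end{example}

\begin{remark}[Scope of the argument]
Hypothesis \textup{(H2)} is what reduces the problem to one odd and two even
orbits. With four or more orbits, the integers \(r_{\mathrm{ev}}\) and
\(r_{\mathrm{od}}\) are no longer determined by Lemma~\ref{lem:single}, and the
proof does not show that a nondegenerate flow in \(\R^6\) has three or infinitely
many prime closed characteristics. We also make no assertion about degenerate
flows, or about semisimplicity of the return map of the third orbit.
\end{remark}

\end{document}
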